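\documentclass[reqno,letterpaper,oneside]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\lk}{lk}

\begin{document}

\title{Approximate Heawood embeddings in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
K\"uhnel's four-dimensional version of Heawood's inequality says that a simply connected $4$-manifold containing the complete $2$-complex on $n$ vertices has second Betti number at least $\frac1{10}\binom{n-4}{3}$. Only a few sporadic examples attain this bound.

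We show that the bound is asymptotically sharp, which gives an approximate Ringel--Youngs theorem in dimension four. The embedding is found by a random greedy process that packs the complete $2$-complex with $2$-skeleta of a fixed triangulated $4$-manifold having many more triangles than edges. To supply such manifolds we construct simply connected $4$-manifolds with $n$ vertices and $\Omega(n^3)$ triangles, which is the largest possible order of magnitude.
\end{abstract}

\section{Introduction}
Heawood's inequality states that a surface containing the complete graph $K_n$ has first Betti number (mod~$2$) at least $\frac13\binom{n-3}{2}$. By the Map Color Theorem of Ringel and Youngs~\cite{RY} this is sharp for every~$n\ge 3$, up to rounding. K\"uhnel~\cite{K94,K95} proposed an extension to higher dimensions (see~\cite{K23} for a survey), and this paper concerns its first case, dimension four.

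Let $\Delta_n$ be the simplicial complex formed by all subsets of $[n]$ of size at most three. For a finite complex~$X$ of dimension at most two, let $b(X)$ be the minimum of the Betti number $b_2(M)$ over all closed simply connected $4$-manifolds $M$ into which $X$ embeds. Manifolds, triangulations and embeddings are piecewise linear (PL) throughout. K\"uhnel conjectured that, for $n\ge 4$,
\begin{equation}\label{eq:K}
b(\Delta_n)\ \ge\ \frac{1}{10}\binom{n-4}{3}.
\end{equation}
Weaker bounds, which also apply to more general maps, were obtained in~\cite{GMPPTW,PT,DS}. Adiprasito~\cite{A} proved the conjecture for PL embeddings.

For surfaces the difficult half of the theorem is the construction, and in dimension four little is known about this half. Equality holds in~\eqref{eq:K} when $\Delta_n$ is the $2$-skeleton of a triangulated closed $4$-manifold. Such triangulations are called \emph{$3$-neighborly}.

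\begin{question}\label{q:exact}
Are there infinitely many $3$-neighborly triangulated closed $4$-manifolds?
\end{question}
\noindent
The known examples are the $6$-vertex sphere, the $9$-vertex complex projective plane of K\"uhnel and Banchoff~\cite{KB}, and the $16$-vertex K3 surface of Casella and K\"uhnel~\cite{CK}. We do not settle Question~\ref{q:exact}. It has two natural approximate forms, one for embeddings and one for triangulations.

\begin{question}\label{q:approx}
\textup{(a)} Is~\eqref{eq:K} asymptotically sharp?
\textup{(b)} Are there arbitrarily large triangulated closed $4$-manifolds in which a positive proportion of all vertex triples are faces?
\end{question}
\noindent
To our knowledge both were open. Spending one surgery on each triangle gives $b(\Delta_n)\le n^3/3$, which is twenty times the lower bound. For~(b) we are not aware of any earlier family with more than $O(n^2)$ triangles, where $n$ is the number of vertices. We answer both parts in the affirmative.

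\begin{theorem}[Main result]\label{thm:top}
We have $b(\Delta_n)=(1+o(1))\,n^3/60$.
\end{theorem}

We write $f_j$ for the number of $j$-dimensional faces of a complex.

\begin{theorem}[Dense triangulations]\label{thm:block}
For every integer $q\ge 8$ there is a triangulated closed simply connected $4$-manifold $M_q$ with
\[
f_0=24q,\qquad f_1=114q^2+36q,\qquad f_2=80q^3+O(q^2),\qquad b_2=8q^3-16q^2+12q-2 .
\]
\end{theorem}
\noindent
Every triangulated closed $4$-manifold satisfies the Dehn--Sommerville relations
\begin{equation}\label{eq:DS}
f_2=4f_1-10f_0+10\chi \qquad\text{and}\qquad f_4=2f_1-6f_0+6\chi ,
\end{equation}
and vertices can be added by subdividing facets. Hence the largest values of $f_2$, $f_4$ and $\chi$ among closed $n$-vertex $4$-manifolds are all $\Theta(n^3)$.

Our proof of Theorem~\ref{thm:top} resembles in outline the argument by which Bohman and Warnke~\cite{BW} and, independently, Glock, K\"uhn, Lo and Osthus~\cite{GKLO} found approximate Steiner triple systems of large girth. A random greedy process covers almost everything, and the requirements beyond disjointness turn out not to affect the leading term. In~\cite{BW} these requirements are local and are enforced during the process. Here the requirement is that all chosen pieces fit into one manifold, and it can be enforced afterwards. Our process removes from $\Delta_n$ the triangles of random copies of $M_q$, for a large fixed~$q$. Each step removes $\Theta(q^3)$ triangles, while fitting the new copy to the others costs only $O(q^2)$. Random packings were used in a similar spirit by Archdeacon and Grable~\cite{AG} and by R\"odl and Thomas~\cite{RT} to find the genus of random graphs, and our result also holds for random complexes (see Theorem~\ref{thm:random}).

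Section~\ref{sec:process} defines the process and predicts its trajectory. In Section~\ref{sec:analysis} we confirm the prediction and turn the packing into an embedding. Section~\ref{sec:block} contains the construction of $M_q$ and can be read on its own. We end with some open problems in Section~\ref{sec:conclusion}.

\section{The block-removal process}\label{sec:process}
Let $\cH=\cH(n,\rho)$ be the random subcomplex of $\Delta_n$ which has all vertices and edges, and contains each triangle independently with probability~$\rho$. Thus $\cH(n,1)=\Delta_n$. Put $h:=f_2(\cH)$.

Fix a $2$-complex $B$, the \emph{block}, with $v$ vertices and $k\ge2$ triangles. A \emph{copy} of $B$ is an injection from $V(B)$ to~$[n]$, and its triangles are the images of the triangles of~$B$. Let $\cH_0$ be the set of triangles of~$\cH$. A copy is \emph{available} at step~$i$ if all its triangles lie in~$\cH_i$. The \emph{block-removal process} picks an available copy uniformly at random and deletes its triangles from $\cH_i$ to form~$\cH_{i+1}$. It stops when no copy is available.

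\subsection{Key variables and trajectory equations}
Let $Q(i)$ be the set of copies available at step~$i$. For $\tau\in\cH_i$, let $Q_\tau(i)$ consist of those which have $\tau$ as a triangle. With $t:=i/h$ and $p=p(t):=1-kt$ we have $|\cH_i|=ph$, and
\begin{equation}\label{eq:Q}
|Q(i)|=\frac1k\sum_{\tau\in\cH_i}|Q_\tau(i)| .
\end{equation}
As in~\cite{BW}, we expect $\cH_i$ to resemble a random subset of $\cH_0$ of density~$p$. This suggests that $|Q_\tau(i)|$ stays close to
\[
\hat d(t):=p^{k-1}D,\qquad\text{where}\qquad D:=6k\,\frac{(n-3)!}{(n-v)!}\,\rho^{k-1}.
\]
The trajectory vanishes only at $p=0$, so the process should use almost all triangles.

\subsection{Main technical results: Dynamic concentration and gluing}
The first statement confirms this prediction. Results of this kind are well known~\cite{S,RTh,BB}, and we include a short proof along the lines of~\cite{BW}.

\begin{lemma}[Dynamic concentration]\label{lem:dyn}
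There is $A=A(B)>0$ such that the following holds for every fixed $\varepsilon\in(0,1)$ and all $\rho\ge n^{-1/(10k)}$. With probability $1-o(1)$ the process makes at least $m_0:=\lfloor(1-\varepsilon)h/k\rfloor$ steps, and
\begin{equation}\label{eq:dyn}
|Q_\tau(i)|=\hat d(t)\pm p^{-A}n^{-1/5}D\qquad\text{for all $0\le i\le m_0$ and $\tau\in\cH_i$}.
\end{equation}
\end{lemma}

The chosen copies share no triangles, but they share many edges and vertices. The second statement says that the cost of this overlap is linear in the number of edges.

\begin{lemma}[Gluing]\label{lem:glue}
Let $X_1,\dots,X_m$ be subcomplexes of a finite $2$-complex $X$, no two of which have a common triangle. If exactly $\ell$ triangles of $X$ lie in none of them, then
\[
b(X)\le\sum_{j=1}^m\bigl(b(X_j)+4f_1(X_j)\bigr)+2\ell .
\]
\end{lemma}

\begin{remark}\label{rem:key}
Let $B$ be the $2$-skeleton of a triangulated closed simply connected $4$-manifold. Every vertex has degree at least five, so~\eqref{eq:DS} gives $b(B)\le\chi-2\le f_2(B)/10$. This is the rate required by~\eqref{eq:K}. However, the gluing term is negligible only if $f_1(B)/f_2(B)$ is small, and this is why we need Theorem~\ref{thm:block}.
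\end{remark}

These ingredients give the following result, whose case $\rho=1$ is Theorem~\ref{thm:top}.

\begin{theorem}\label{thm:random}
For every $\delta>0$ there is $c>0$ such that, for $n^{-c}\le\rho\le1$, with probability $1-o(1)$ we have $b(\cH(n,\rho))=(1\pm\delta)\rho n^3/60$.
\end{theorem}

\section{Analyzing the process: Proof of Theorem~\ref{thm:random}}\label{sec:analysis}

\subsection{Supermartingale estimates: Proof of Lemma~\ref{lem:dyn}}
Put $e(t):=p^{-A}n^{-1/5}D$ and $\Gamma:=n^{-1/2}D$, and note that $D=\Omega(n^{v-3-1/10})$. Two distinct triples are both triangles of at most $O(n^{v-4})\le\Gamma$ copies.

\smallskip\noindent\textbf{Initial conditions.}
Fix a triple $\tau$. The number of copies which have $\tau$ as a triangle, and have all their other triangles in~$\cH$, has mean~$D$. For $j=1,2,3$ there are $O(n^j)$ triples with $j$ vertices outside~$\tau$, and each affects this number by $O(n^{v-3-j})$. By the bounded differences inequality, a deviation of $n^{v-3-1/3}\le e(0)/2$ has probability $\exp(-\Omega(n^{1/3}))$. We may therefore fix an outcome of $\cH$ with $h\ge n$ and $|Q_\tau(0)|=D\pm e(0)/2$ for all $\tau\in\cH_0$.

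\smallskip\noindent\textbf{Trend.}
Let $\cF_i$ be the natural filtration. For $\tau\in\cH_0$ define
\[
Z^\pm_\tau(i):=\pm\bigl(|Q_\tau(i)|-\hat d(t)\bigr)-e(t).
\]
If $\tau$ is deleted in step $i+1$, we formally set $|Q_\tau(i+1)|:=|Q_\tau(i)|$. We stop $Z^\pm_\tau$ once $\tau$ is deleted, one of the estimates~\eqref{eq:dyn} fails, or $i=m_0$.

Consider a step $i$ before this happens. Since $p\ge\varepsilon$ we have $\Gamma\le e=o(\hat d)$, so~\eqref{eq:Q} gives $|Q(i)|=ph(\hat d\pm e)/k>0$. For each copy in $Q_\tau(i)$, the number of available copies which share a triangle with it but do not use $\tau$ is $(k-1)(\hat d\pm e)+O(\Gamma)$. Writing $\Delta$ for one-step changes, we obtain
\[
\E\bigl(\Delta|Q_\tau(i)|\bigm|\cF_i\bigr)=-\frac{k(k-1)\hat d+O(e)}{ph},\qquad
\Delta\hat d=-\frac{k(k-1)\hat d}{ph}+O\Bigl(\frac{D}{h^2}\Bigr),\qquad
\Delta e\ge\frac{Ake}{ph}.
\]
For large $n$ these implicit constants depend only on~$B$, and $D/h\le e$. Hence both stopped sequences are supermartingales when $A=A(B)$ is large enough.

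\smallskip\noindent\textbf{Boundedness.}
A step which does not delete $\tau$ changes $|Q_\tau|$ by at most $k\Gamma$. Thus $|\Delta Z^\pm_\tau|\le C=O(\Gamma)$, and the last display gives $\sum_i\E(|\Delta Z^\pm_\tau(i)|\mid\cF_i)\le V=O(D)$. By Freedman's inequality~\cite{F}, in the form used in~\cite{BW}, such a supermartingale ever exceeds its initial value by $x$ with probability at most $\exp(-x^2/(2C(V+x)))$. For $x=e(0)/2$ this is $\exp(-\Omega(n^{1/10}))$. Since $Z^\pm_\tau(0)\le-e(0)/2$, a union bound over $\tau$ and the sign completes the proof.\qed

\subsection{Assembling the copies: Proof of Lemma~\ref{lem:glue}}
An edge $uw$ of a complex satisfies the \emph{link condition} if $\lk(u)\cap\lk(w)=\lk(uw)$. We use two known results.
\begin{itemize}
\item[(F)] (Adiprasito and Pat\'akov\'a~\cite{AP}) If a finite complex has a PL embedding into a PL manifold~$M$, then it is a subcomplex of some triangulation of~$M$.
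\item[(N)] (Nevo~\cite{N}) In a triangulated closed PL manifold, contracting an edge which satisfies the link condition gives a PL homeomorphic complex.
\end{itemize}

\begin{claim}\label{cl:ops}
Let $X$ and $X'$ be finite complexes of dimension at most two.
\begin{itemize}
\item[\textup{(i)}] We have $b(X\sqcup X')\le b(X)+b(X')$, and adding a vertex or an edge does not increase~$b$.
\item[\textup{(ii)}] Adding a triangle whose edges are present increases $b$ by at most two.
\item[\textup{(iii)}] Contracting an edge which satisfies the link condition does not increase~$b$.
\end{itemize}
\end{claim}
\begin{proof}
Part~(i) follows by taking connected sums and by general position. For the other parts, embed $X$ in a closed simply connected $4$-manifold $M$ with $b_2(M)=b(X)$.

(ii) As $M$ is simply connected, the embedding extends to a PL map on the new triangle~$\tau$. In general position relative to $X$ this map has finitely many multiple points, and each of them involves an interior point of~$\tau$. After deleting a large enough open concentric triangle from $\tau$, we therefore have an embedding of $X$ together with an annulus. Let $C$ be the inner boundary circle of this annulus, and let $U\cong S^1\times D^3$ be a small regular neighborhood of $C$ which meets the annulus in a collar.

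The annulus meets $\partial U\cong S^1\times S^2$ in a circle~$C'$. A cross-section of $U$ at an interior point of an edge of~$C$ meets the annulus in one radius, so $C'$ crosses its boundary sphere exactly once. By the light bulb trick we may choose the product structure so that $C'=S^1\times\{\mathrm{pt}\}$. Now replace $U$ by $D^2\times S^2$. The disk $D^2\times\{\mathrm{pt}\}$ completes the embedding of~$\tau$. The complement of $U$ is simply connected by general position, so the new manifold is simply connected as well. Its Euler characteristic is $\chi(M)+2$.

(iii) Let $uw$ be the edge. By (F) we may regard $X$ as a subcomplex of~$M$. Stellarly subdivide all faces outside $X$, in order of decreasing dimension. This makes $X$ an induced subcomplex of a triangulation~$M'$. Repeat the subdivision to obtain~$M''$. A face of $M''$ consists of a possibly empty face $\sigma\in X$ and the barycenters of a possibly empty chain $\eta_1\subsetneq\dots\subsetneq\eta_j$ in $M'\setminus X$ with $\sigma\subseteq\eta_1$.

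Suppose that such a face lies in the links of both $u$ and~$w$. If $j=0$, it lies in $\lk(uw)$ by the link condition in~$X$. If $j\ge1$, then $\sigma\cup\{u,w\}\subseteq\eta_1$. As $X$ is induced in $M'$ we get $\sigma\cup\{u,w\}\in X$, and again the face lies in $\lk(uw)$. So (N) applies to $M''$, and the contracted manifold contains the contracted complex.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:glue}]
By Claim~\ref{cl:ops}(ii) we may assume $\ell=0$. Order the vertices of~$X$. Take the disjoint union of the graph of $X$ and of copies of $X_1,\dots,X_m$, and write $u^j$ for the copy of $u\in V(X_j)$. Add all edges~$uu^j$. For each edge $uw$ of $X_j$ with $u<w$, also add the edge $u^jw$ and the two \emph{connecting} triangles $u^jw^jw$ and $u^juw$. By Claim~\ref{cl:ops}, the value of $b$ for the resulting complex is at most $\sum_j(b(X_j)+4f_1(X_j))$.

For each $j$, contract $w^j$ to $w$ for all $w\in V(X_j)$, in decreasing order of~$w$. The final result is $X$, so it remains to check the link condition. When $ww^j$ is contracted, the neighbors of $w^j$ other than $w$ are of the form $u^j$ with $u<w$, or $u$ with $u>w$, where $uw\in X_j$. Each of them forms a connecting triangle with~$ww^j$. Thus every common vertex of the two links lies in $\lk(ww^j)$.

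A common edge of the two links would give two triangles which become the same triangle of $X$ when superscripts are erased. This is impossible, because connecting triangles degenerate under this map, and each triangle of $X$ lies in only one~$X_j$.
\end{proof}

\subsection{The lower bound, and completing the proof}
We need the following form of Adiprasito's inequality. It plays no role in our upper bounds.

\begin{theorem}[Adiprasito~\cite{A}]\label{thm:lower}
Every finite $2$-complex $X$ satisfies $10\,b(X)\ge f_2(X)-4f_1(X)-5f_0(X)$.
\end{theorem}
\noindent
We recall how this follows from the Lefschetz theorem for manifolds. By (F), let $X$ be a subcomplex of a triangulated $M$ attaining $b(X)$. Let $\mathcal A$ be the quotient of the face ring $\F[M]$ by five generic linear forms, over a suitable field $\F$ of characteristic two. By Novik and Swartz~\cite{NS}, the kernel of the map from $\mathcal A$ to its Gorenstein quotient $\bar{\mathcal A}$ has dimension $\binom53b_2(M)$ in degree three. By~\cite{A,APP}, multiplication by a sixth generic linear form maps $\bar{\mathcal A}_2$ onto $\bar{\mathcal A}_3$. So the quotient of $\F[M]$ by all six forms has dimension at most $10b_2(M)$ in degree three. It surjects onto the corresponding quotient of $\F[X]$, whose dimension in that degree is at least $\dim\F[X]_3-6\dim\F[X]_2=(f_2+2f_1+f_0)-6(f_1+f_0)$.

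\begin{proof}[Proof of Theorem~\ref{thm:random}]
Fix $\varepsilon>0$ small in terms of~$\delta$. By Theorem~\ref{thm:block} we can choose $q$ so that the $2$-skeleton $B$ of $M_q$ satisfies $4f_1(B)\le\varepsilon k$, where $k=f_2(B)$. Put $c:=1/(10k)$. With probability $1-o(1)$ we have $h=(1+o(1))\rho n^3/6$, and by Lemma~\ref{lem:dyn} the process finds $m_0\le h/k$ triangle-disjoint copies of $B$ which miss at most $\varepsilon h+k$ triangles. Lemma~\ref{lem:glue} and Remark~\ref{rem:key} now give
\[
b(\cH)\le\frac hk\Bigl(\frac k{10}+\varepsilon k\Bigr)+2(\varepsilon h+k)\le\Bigl(\frac1{10}+4\varepsilon\Bigr)h .
\]
Theorem~\ref{thm:lower} gives $b(\cH)\ge h/10-O(n^2)=(1-o(1))h/10$.
\end{proof}

\section{Constructing the blocks: Proof of Theorem~\ref{thm:block}}\label{sec:block}
Fix $q\ge8$ and put $N:=4q$. We first define a complex $K$ with $12q$ vertices and $48q^3$ facets, which is singular along $O(q^2)$ edges. We then remove the singularities by splitting half of the vertices into three. Pure complexes are identified with their sets of facets, and $*$ denotes the join.

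We repeatedly use one standard fact: replacing a full-dimensional ball in a triangulated sphere by the cone over its boundary, with a new apex, gives a sphere again. We call this \emph{coning off} the ball. Our vertex links arise by coning off diagonal bands in a join of two cycles, a device which Nevo, Santos and Wilson~\cite{NSW} used (for joins of paths) to construct many $3$-spheres.

\subsection{The complex $K$ and its links}
A \emph{label} on a pair $\{i,j\}\subseteq\{1,2,3,4\}$ is a choice of odd residues $x_{ij}=-x_{ji}\in\Z_N$. The vertices of $K$ are the labels, so they fall into six \emph{classes} $ij$ of size~$2q$. Five labels from distinct classes form a facet of $K$ if the following conditions hold whenever all the labels involved are among the five:
\begin{align}
x_{ij}+x_{jk}+x_{ki}&=\pm1 &&\text{for distinct $i,j,k$},\label{eq:T}\\
x_{ij}&\equiv x_{kl}\pmod 4 &&\text{for even permutations $(i,j,k,l)$}.\label{eq:P}
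\end{align}
For a single triple $ijk$, condition~\eqref{eq:T} describes the classical triangular embedding of $K_{2q,2q,2q}$ in a surface. Even permutations of $\{1,2,3,4\}$ act on $K$ and are transitive on the classes. Hence it suffices to describe the link $L$ of a vertex $z=x_{12}$.

We give the vertices of the other five classes the coordinates
\[
s=x_{13}\ \text{ or }\ s=x_{23}+z,\qquad\quad r=x_{14}-z\ \text{ or }\ r=x_{24},\qquad\quad y=x_{34}-z .
\]
This identifies the classes $13$ and $23$ together with the vertices of an $N$-cycle $S$ on $\Z_N$, and the classes $14$ and $24$ with a second such cycle~$R$. We write faces of the $3$-sphere $S*R$ in the form $[s,s+1;\,r]$, listing the vertices of $S$ first. The \emph{differences} of a face are the values $r-s$ on its edges between $S$ and~$R$. For a facet containing~$z$, conditions~\eqref{eq:T}--\eqref{eq:P} now say precisely the following:
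\begin{itemize}
\item two vertices of $S$ are consecutive, and so are two vertices of $R$ (from the triples $123$ and $124$);
\item every even difference is $2$ modulo $4$ (from $x_{13}\equiv x_{42}$ and $x_{14}\equiv x_{23}$);
\item if a vertex $y$ is present, then $y\in Y:=4\Z_N$ (from $x_{12}\equiv x_{34}$), and every odd difference equals $y\pm1$ (from the triples $134$ and $234$).
\end{itemize}

Let $C_d$ be the set of tetrahedra $[s,s+1;\,r,r+1]$ with $r-s=d$. These sets partition the tetrahedra of $S*R$. A triangle with differences $\{d,d+1\}$ lies in one tetrahedron of $C_d$ and one of~$C_{d+1}$. For $y\in Y$ put
\[
V_y:=C_{y-1}\cup C_y\cup C_{y+1}\qquad\text{and}\qquad T_y:=\partial V_y .
\]
Then $T_y$ consists of the triangles with differences $\{y+1,y+2\}$ or $\{y-1,y-2\}$, and the list above gives
\begin{equation}\label{eq:L}
L=\bigcup_{d\equiv2\ (\mathrm{mod}\ 4)}C_d\ \cup\ \bigcup_{y\in Y}y*T_y .
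\end{equation}
So $L$ is obtained from $S*R$ by replacing each $V_y$ with the cone over its boundary. It has $9q$ vertices and $5qN$ tetrahedra, whence
\begin{equation}\label{eq:fK}
f_1(K)=54q^2\qquad\text{and}\qquad f_4(K)=48q^3 .
\end{equation}

\begin{remark}\label{rem:sym}
The tetrahedra of $V_y$ are exactly the quadruples $x_{13},x_{14},x_{23},x_{24}$ which, together with the labels $z$ and $y$, satisfy~\eqref{eq:T} on all four triples. This description is symmetric in $z$ and~$y$. Hence the complex which is replaced by a cone with apex $z$ in the link of $y$ is the same complex~$V_y$.
\end{remark}

\subsection{Cutting a link into slices}
For $s\in S$ and $y\in Y$, and with $r:=s+y$, let $E_{s,y}$ be the disk $[s;\,r-1,r]\cup[s;\,r,r+1]$. Let $\gamma_{s,y}$ be its boundary $4$-cycle. For an arc $I$ of $S$ running upwards from $a$ to~$b$, let $V_y(I)$ consist of the tetrahedra of $V_y$ which contain an edge of~$I$.

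\begin{claim}\label{cl:torus}
If $I$ has between $1$ and $N-3$ edges, then $V_y(I)$ is a $3$-ball with $E_{a,y}$ and $E_{b,y}$ in its boundary. If $I$ has three edges and $J$ is the complementary arc, then $V_y(I)\cap V_y(J)$ is the disjoint union of these two disks. In particular $V_y$ is a solid torus, and the link in $L$ of each vertex of $S\cup R$ is a $2$-sphere.
\end{claim}
\begin{proof}
The edge $[s,s+1]$ contributes its join with the path from $s+y-1$ to $s+y+2$ in~$R$, which is a ball. Add these balls in order. The last vertex of each path is new, as at most $N$ consecutive vertices of $R$ are used in total. So each ball meets the union of the earlier ones exactly in the disk $E_{s,y}$, and the first assertion follows.

For the second, $I$ and $J$ share only $a$ and $b=a+3$. The two corresponding paths in $R$ overlap in the two disjoint three-vertex paths centered at $a+y$ and~$b+y$, which gives the stated intersection. Thus $V_y\subseteq S*R$ is a solid torus, and all its vertices lie on its boundary. By~\eqref{eq:L}, the link in $L$ of a vertex of $S\cup R$ arises from its link in $S*R$ by coning off disks.
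\end{proof}

For an edge $[s,s+1]$ of $S$, its \emph{slice} consists of the following five tetrahedra for each $y\in Y$, where again $r=s+y$:
\begin{gather*}
[s,s+1;\,r+2,r+3],\qquad y*[s,s+1;\,r-1],\qquad y*[s,s+1;\,r+2],\\
y*[s;\,r+1,r+2],\qquad y*[s+1;\,r-1,r].
\end{gather*}
By~\eqref{eq:L} the slices partition the tetrahedra of~$L$. Let $L_I$ be the union of the slices of the edges of~$I$, which is empty if $I$ is a single vertex. Finally, let
\[
D_s:=\bigcup_{y\in Y}\Bigl(y*\gamma_{s,y}\ \cup\ [s;\,s+y+1,s+y+2]\ \cup\ [s;\,s+y+2,s+y+3]\Bigr).
\]
This is the disk $s*R$ with each edge $[s;\,s+y]$ subdivided by~$y$. It has $6q$ triangles and boundary~$R$. Adding up the boundaries of the listed tetrahedra modulo two, we find that the slice of $[s,s+1]$ has boundary $D_s+D_{s+1}$. Therefore
\begin{equation}\label{eq:bd}
\partial L_I=D_a+D_b\pmod 2 .
\end{equation}

\begin{claim}\label{cl:sphere}
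Let $I$ be an arc from $a$ to $b$ with at most $N-3$ edges, possibly none, and let $u,u'$ be new vertices. Then
\[
\Lambda(I;u,u'):=L_I\ \cup\ u*D_a\ \cup\ u'*D_b\ \cup\ uu'*R
\]
is a $3$-sphere.
\end{claim}
\begin{proof}
Close $I$ to a cycle $S'$ using the path $b,u',u,a$. In the sphere $S'*R$ consider the subcomplexes $B_y:=V_y(I)\cup u*E_{a,y}\cup u'*E_{b,y}$ for $y\in Y$. By Claim~\ref{cl:torus} each is a ball (if $I$ has no edges, it is the suspension of a disk), and no two share a tetrahedron. The tetrahedra outside all $B_y$ are exactly those of $\Lambda(I;u,u')$ with no vertex in~$Y$. Moreover, $\partial B_y$ consists of $u*\gamma_{a,y}$, $u'*\gamma_{b,y}$, and the four triangles joined to $y$ in each slice of~$I$. So coning off all the $B_y$ gives $\Lambda(I;u,u')$.
\end{proof}

\subsection{Splitting vertices}
Let $Z$ be the set of the $6q$ vertices in the classes $12$, $23$ and~$31$. We transfer the above notation to all $z\in Z$ using the cyclic permutations of $1,2,3$. The cycle $S$ of such a vertex then lies in $Z$, while $R$ and $Y$ are disjoint from~$Z$.

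\begin{claim}\label{cl:disjoint}
One can choose, for each $z\in Z$, an arc $I$ with three edges in its cycle $S$ so that the sets of facets $z*L_I$ are pairwise disjoint.
\end{claim}
\begin{proof}
Let $\Sigma$ be the set of triples $(x_{12},x_{23},x_{31})$ satisfying~\eqref{eq:T}. The members of $\Sigma$ containing $z$ correspond to the edges of its cycle~$S$. Call $x_{23}-x_{12}$ the \emph{level} of a triple. Triples with two common vertices have levels at distance at most two in~$\Z_N$.

Each $z\in Z$ lies in a triple of any given even level~$\nu$. This is clear in the classes $12$ and~$23$. In the class $31$ we must solve $2x_{12}=-z-\nu\pm1$ with $x_{12}$ odd, which is possible for one choice of sign. Choose for $z$ a triple of level $0$, $10$ or $20$ according to its class, and let $I$ consist of the corresponding edge of $S$ and its two neighbors. Then every member of $\Sigma$ which contains $z$ and a vertex of $I$ is within distance four of the chosen level.

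Every facet in $z*L_I$ contains $z$ and a vertex of~$I$, and the vertices of $Z$ in any facet lie in a common member of~$\Sigma$. If a facet belonged to the sets of two different vertices, their classes would differ. Some level would then be within distance four of two of $0,10,20$, which is impossible as $N\ge32$.
\end{proof}

We can now define $M_q$. For each $z\in Z$, with its arc $I$ from $a$ to $b=a+3$, take two new vertices $z',z''$. The \emph{split at $z$} deletes the facets $z*L_I$ and inserts
\begin{equation}\label{eq:split}
z'*L_I\ \cup\ zz'*D_a\ \cup\ z'z''*D_b\ \cup\ z''z*D_b\ \cup\ zz'z''*R .
\end{equation}
By Claim~\ref{cl:disjoint}, different splits delete different facets of~$K$. Let $M_q$ be the pure complex obtained by performing all of them.

\begin{claim}\label{cl:mfd}
Every vertex link of $M_q$ is a $3$-sphere.
\end{claim}
\begin{proof}
The links of $z'$ and $z''$ are $\Lambda(I;z,z'')$ and $\Lambda(\{b\};z',z)$, so Claim~\ref{cl:sphere} covers the new vertices. For an old vertex we may perform the splits in any order. We first make its link a sphere, and then show that the remaining splits keep it one.

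\smallskip\noindent\textbf{Vertices in $Z$.}
The split at $z$ turns the link of $z$ into the sphere $\Lambda(J;z'',z')$, where $J$ is the arc complementary to~$I$.

\smallskip\noindent\textbf{Vertices outside $Z$.}
Let $y$ be such a vertex. By~\eqref{eq:L} and Remark~\ref{rem:sym}, its link in $K$ is a $3$-sphere in which a solid torus $V_y$ has been replaced by $z*T_y$, for each of the $q$ vertices $z\in Z$ whose set $Y$ contains~$y$. Fix one of these vertices~$z$. The disjoint cycles $\gamma_{a,y}$ and $\gamma_{b,y}$ cut $T_y$ into two annuli $A_I\subseteq\partial V_y(I)$ and $A_J\subseteq\partial V_y(J)$. By~\eqref{eq:split}, the split at $z$ replaces $z*T_y$ with the union of
\[
z'*\bigl(A_I\cup z''*\gamma_{b,y}\bigr)\qquad\text{and}\qquad z*\bigl(A_J\cup z'*\gamma_{a,y}\cup z''*\gamma_{b,y}\bigr).
\]
These are cones over a disk and over a $2$-sphere, so both are $3$-balls. They meet in the two disjoint disks $z'*\gamma_{a,y}$ and $z''*\gamma_{b,y}$, and the remaining parts of their boundaries are $A_I$ and~$A_J$. By Claim~\ref{cl:torus}, the balls $V_y(I)$ and $V_y(J)$ are arranged in the same way. Extending the identity of $T_y$ first over the disks and then over the balls, we get a PL homeomorphism from the new piece to~$V_y$. After these $q$ splits the link of $y$ is therefore a sphere.

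\smallskip\noindent\textbf{The remaining splits.}
Let $w$ be an old vertex, and consider any other split, at $z$ say, which affects its link. Then $w$ lies in the arc $I$ or the cycle $R$ of~$z$. Let $\lambda$, $\alpha$ and $\beta$ be the links of $w$ in $L_I$, $D_a$ and~$D_b$; terms involving $\alpha$ or $\beta$ are omitted when $w$ is not in the corresponding disk. By Claim~\ref{cl:torus} and~\eqref{eq:bd}, $\lambda$ is a nonempty set of triangles in a $2$-sphere, with boundary $\alpha+\beta$ modulo two. There are three cases.
\begin{itemize}
\item If $w$ is an inner vertex of $I$, this boundary is empty.
\item If $w\in\{a,b\}$, one of $\alpha,\beta$ is a cycle and the other is absent.
\item If $w=r\in R$, then $\alpha$ is a path from $r-1$ to $r+1$. Each of its inner vertices is either $a$ or a vertex $y$ with $r-a-y\in\{0,\pm1\}$. The same holds for $\beta$ with $b$ in place of~$a$. Since $b=a+3$, the two paths have no common inner vertex, so they form a cycle.
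\end{itemize}
Thus $\lambda$ is a $2$-sphere or a disk, and $z*\lambda$ is a $3$-ball in the link of~$w$. Cone it off with apex $z'$ to obtain $z'*\lambda\cup zz'*(\alpha\cup\beta)$. Then, if $\beta$ is present, cone off the ball $zz'*\beta$ with apex~$z''$. The outcome is exactly the link of $w$ in~\eqref{eq:split}. So the link of $w$ remains a sphere.
\end{proof}

\subsection{Fundamental group and face numbers}
By Claim~\ref{cl:mfd}, $M_q$ is a triangulated closed PL $4$-manifold. Let $W$ be the union of the classes $14$, $24$ and~$34$. In~\eqref{eq:L} every pair $s,r$ with odd difference is an edge. By symmetry, any three labels on the three pairs through one index form a triangle of~$K$. The splits do not change the faces inside~$W$. Hence the induced subcomplex $M_q[W]$ is the join of three nonempty discrete sets, and so it is simply connected.

Every facet of $K$, and every facet in~\eqref{eq:split}, has at most three vertices outside~$W$. These vertices therefore induce a subcomplex of dimension at most two, whose complement deformation retracts onto~$M_q[W]$. In a $4$-manifold, points and loops can be pushed off a $2$-complex. It follows that $M_q$ is connected and simply connected.

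Each of the $6q$ splits adds two vertices, and increases the number of facets by $3\cdot6q+N=22q$. It removes the two edges from $z$ to the inner vertices of~$I$. It adds the three edges of $zz'z''$, a further $5q+4$ edges at~$z'$, and a further $5q+1$ edges at~$z''$. With~\eqref{eq:fK} this gives
\[
f_0=24q,\qquad f_1=54q^2+6q(10q+6)=114q^2+36q,\qquad f_4=48q^3+132q^2 .
\]
By~\eqref{eq:DS} we obtain $\chi=8q^3-16q^2+12q$ and $f_2=80q^3+O(q^2)$. Since $b_2=\chi-2$, Theorem~\ref{thm:block} is proved.\qed

\section{Concluding remarks}\label{sec:conclusion}
The Betti numbers of $M_q$ are those of a smooth complex surface of degree $2q$ in $\mathbb{CP}^3$. We expect $M_q$ to triangulate this surface, but we have not proved it.

Theorem~\ref{thm:top} determines the constant for embeddings, whereas Theorem~\ref{thm:block} determines only the order of magnitude for triangulations. The reason is that Lemma~\ref{lem:glue} gives no control over the number of vertices needed to triangulate the host manifold. We believe that the constant is the same in both problems, which would be a further step towards Question~\ref{q:exact}.

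\begin{conjecture}
There are triangulated closed $4$-manifolds with $n$ vertices and $(1-o(1))\binom n3$ triangles.
\end{conjecture}

K\"uhnel's inequality has a version for $k$-skeleta in $2k$-manifolds, for every~$k$. The analysis of the block-removal process does not depend on the dimension in any essential way. For $k\ge3$ the main missing ingredient is a family of triangulated closed $2k$-manifolds with $f_k/f_{k-1}\to\infty$. Condition~\eqref{eq:P} relies on the pairing of opposite edges of a tetrahedron, and we do not know what should replace it.

\end{document}
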